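\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}

\title[The closing lemma without Floer theory]{The Smooth Closing Lemma on Punctured Surfaces without Floer Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a new proof of Zhou's $C^\infty$-closing lemma for area-preserving diffeomorphisms of finitely punctured surfaces. The proof also covers closed surfaces. It uses no holomorphic curves, no gauge theory, and no earlier closing lemma. The main step is an area estimate for curves in a half-plane, which shows that a small bump perturbation creates a homoclinic orbit through a prescribed open set. The remaining steps belong to topological surface dynamics.
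\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Throughout, $(\Sigma,\omega)$ is a closed connected surface of genus $g$ with an area form, and $P\subset\Sigma$ is a finite set, possibly empty. We write $\omega_0$ for the restriction of $\omega$ to $\Sigma_P=\Sigma\setminus P$. The group $\Diff(\Sigma_P,\omega_0)$ of diffeomorphisms preserving $\omega_0$ carries the strong $C^\infty$-topology, in which it is a Baire space \cite{Hirsch}. A perturbation supported in a fixed compact set is small in this topology as soon as it is $C^\infty$-small. Each element of the group extends to an area-preserving homeomorphism of $\Sigma$, which we denote by the same letter.

\subsection{Statements of results}
We reprove the following theorem of Zhou \cite[Theorem 1.1]{Zhou}.

\begin{thm}[$C^\infty$-closing lemma]\label{main}
Let $U\subset\Sigma_P$ be open and non-empty. Every open neighborhood $\cV$ of a map $\phi\in\Diff(\Sigma_P,\omega_0)$ contains a map with a periodic point in $U$.
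\end{thm}

A further local perturbation makes this periodic point non-degenerate, hence persistent. Letting $U$ run through a countable basis gives the usual consequence.

\begin{cor}[Generic density theorem]
The maps whose periodic points are dense form a residual subset of $\Diff(\Sigma_P,\omega_0)$.
\end{cor}

On closed surfaces, Theorem \ref{main} is due to Asaoka and Irie \cite{AI} for Hamiltonian maps. The general closed case is due to Cristofaro-Gardiner, Prasad and Zhang \cite{CGPZ}, and to Edtmair and Hutchings \cite{EH} combined with \cite{CGPPZ}. These proofs use embedded contact homology or periodic Floer homology, together with their isomorphisms with Seiberg--Witten Floer theory. Zhou deduces the punctured case from the period bounds of \cite{EH,CGPPZ} by $C^0$-approximation. For Hamiltonian maps of closed surfaces there are lighter approaches \cite{Edtmair,MSS}, which still use holomorphic curves.

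The proof below replaces this entire chain of results, and not only its short last step. Its one symplectic ingredient is the min--max value of a finite-dimensional generating function. The other ingredients are facts from surface dynamics, stated in Section \ref{prelim}. The deepest of them, Theorem \ref{finite}, concerns homeomorphisms with finitely many periodic points. It says nothing about where periodic points lie, and it is not needed when $g=0$. We obtain no bounds on periods, and we do not reprove the equidistribution theorem of \cite{Zhou}.

\subsection{A connecting lemma}
The new step is the following statement, which we have not found in the literature. For the creation of homoclinic points in the $C^1$-topology, see Takens \cite{Takens}.

\begin{thm}\label{connect}
Let $B$ be an unstable branch of a saddle of $\phi\in\Diff(\Sigma_P,\omega_0)$, and suppose that $B$ contains a transverse homoclinic point. Let $U$ be an open set meeting $B$. Then every open neighborhood of $\phi$ contains a map with a homoclinic point in $U$, and also a map with a periodic point in $U$.
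\end{thm}

\subsection{Proof outline}
Suppose that no homoclinic point can be created in $U$. Long stable and unstable arcs cut the surface into faces, and area preservation forces a face bordering $B\cap U$ to be very small. Perturb the map by a non-negative bump Hamiltonian. The stable arcs move and cannot cross the unstable ones, so this face keeps its area. However, the motion raises the action along its stable boundary at a definite rate, and a face of small area leaves no room for this. Theorem \ref{connect} follows.

Now suppose that Theorem \ref{main} fails, and let $W$ be a component of the union of the iterates of $U$ under a generic map. Using Theorem \ref{connect} and a count of fixed point indices, we show that only finitely many ends of $W$ are periodic. A small change of flux inside $W$ then creates a periodic orbit through $U$.

Several ideas are borrowed. The use of a one-signed bump comes from Irie \cite{Irie} and from Mather's destruction of invariant circles \cite{Mather88}. Our area estimate is close in spirit to the tetragon estimates of Entov and Polterovich \cite{EP}. Section \ref{genericsection} adapts arguments of Oliveira \cite{Oliveira} and of Le Calvez and Sambarino \cite{LS} to punctured surfaces. The study of an aperiodic domain through prime ends, indices and flux follows Franks and Le Calvez \cite{FL} and Xia \cite{Xia}, who used it to prove the generic density of stable manifolds.

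\subsection{Outline}
Section \ref{prelim} states the results that we quote. Section \ref{mainsection} deduces Theorem \ref{main} from Theorem \ref{connect}, Lemma \ref{generic} and Proposition \ref{ends}. These three statements are proved in Sections \ref{connectsection}, \ref{genericsection} and \ref{endsection}, respectively.

\section{Preliminaries}\label{prelim}

\subsection{Saddles and branches}
A \emph{saddle} is a hyperbolic periodic point $p$. Its four \emph{branches} are the halves into which $p$ divides the immersed lines $W^u(p)$ and $W^s(p)$; they do not contain $p$. If $O$ is the orbit of $p$, a \emph{homoclinic point} of $p$ is a point of $(W^u(O)\cap W^s(O))\setminus O$.

We use the Hartman--Grobman theorem, the $\lambda$-lemma, and the Birkhoff--Smale theorem that transverse homoclinic points are limits of periodic points \cite{KH}. By the $\lambda$-lemma, a cycle of transverse heteroclinic intersections produces a homoclinic point. For the same reason, an unstable branch of $p$ that contains a transverse homoclinic point crosses $W^s(p)$ itself transversally.

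\begin{thm}[Mather]\label{mather}
Let $\psi$ be an orientation- and area-preserving homeomorphism of $\Sigma$, and let $X$ be an invariant continuum.
\begin{enumerate}
\item[(a)] An invariant branch of a fixed saddle that meets $X$ is contained in $X$.
\item[(b)] Suppose that $X$ has more than one point and is the intersection of a nested sequence of closed disk neighborhoods. Suppose that each fixed point in $X$ is a saddle, or is elliptic with non-zero rotation angle. If $\psi$ fixes a prime end of $\Sigma\setminus X$, then $X$ contains a saddle connection, that is, a branch which is both stable and unstable.
\end{enumerate}
\end{thm}

See \cite{Mather81}. In (b), Mather assumes that elliptic points are Moser stable, which is also a generic condition. The form above is contained in \cite[Theorem 1.2]{OC}.

\subsection{Hamiltonians}
Our convention is $\omega(X_H,\cdot)=dH$, and $\varphi^t_H$ denotes the flow. On $\R^2$ we use the form $dx\wedge dy$.

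\begin{thm}[Chaperon--Sikorav]\label{selector}
Let $K:[t_0,t_1]\times\R^2\to\R$ be smooth and compactly supported. Let $u_0:\R\to\R$ be smooth with $u_0'$ compactly supported, and let $L_t$ be the image of the graph of $u_0'$ under the flow of $K$ from time $t_0$ to time $t$. Then there is a Lipschitz function $u(t,x)$ with $u(t_0,\cdot)=u_0$ such that, for almost every $(t,x)$,
\[
(x,\partial_xu)\in L_t\qquad\text{and}\qquad \partial_tu=-K_t(x,\partial_xu).
\]
\end{thm}

The function $u$ is the min--max value of a generating function. See \cite{Chaperon}, and \cite{CV,Roos} for later accounts.

\subsection{Surface homeomorphisms}
All homeomorphisms in this subsection preserve orientation.

\subsubsection{Ends}
Adding the ends to a connected open set $W\subset\Sigma$ gives a closed oriented surface $S$, the \emph{end compactification} of $W$. The ends form a compact totally disconnected subset of $S$, and homeomorphisms of $W$ extend to $S$ \cite{Richards}.

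\subsubsection{Two classical theorems}

\begin{thm}[Poincar\'e--Birkhoff; see {\cite[Section 2.2]{GLP}}]\label{PB}
Consider a homeomorphism of the closed annulus, isotopic to the identity, such that every essential simple loop in the interior meets its image. Fix a lift. Then each reduced fraction $c/d$ strictly between the two boundary rotation numbers is the rotation number of a point of period $d$.
\end{thm}

\begin{thm}[Nielsen]\label{nielsen}
Any lift to the Poincar\'e disk $\D$ of a homeomorphism of a complete hyperbolic surface of finite area extends to a homeomorphism of $\overline\D$. The extension has a periodic point on $\partial\D$.
\end{thm}

See \cite{Nielsen}. For surfaces with cusps, the periodic point is also provided by \cite{LL}, since $\partial\D$ is an equivariant quotient of the boundary of the free fundamental group.

\subsubsection{Maps with finitely many periodic points}
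Let $F$ be a homeomorphism of a surface $S$ that preserves a non-atomic probability measure $\mu$ of full support. By the Oxtoby--Ulam theorem, the results below apply to such a measure just as they do to area.

\begin{thm}\label{annulus}
Let $S$ be the open annulus, and let $F$ be isotopic to the identity.
\begin{enumerate}
\item[(a)] If $F$ has a periodic point, then it has infinitely many \cite{Franks}.
\item[(b)] If $F$ has no periodic point, then almost all points have one and the same irrational rotation number. Moreover, a lift of $F$ has bounded angular displacement in suitable continuous coordinates on $S$ \cite{BCL}.
\end{enumerate}
\end{thm}

Now let $S$ be closed. Represent an $F$-invariant class $a\in H^1(S;\Z)$ by a map $f:S\to\R/\Z$. Then $f\circ F-f$ lifts to a real function, whose $\mu$-integral defines the \emph{flux} $\theta_F(a)\in\R/\Z$. It does not depend on $f$ and is additive in $a$. The definition gives
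\begin{equation}\label{flux}
\theta_{F\circ h}=\theta_F+\theta_h,\qquad
\theta_{F^k}(a)=\theta_F\Big(\sum_{j=0}^{k-1}(F^j)^*a\Big).
\end{equation}
In the first formula, $h$ preserves $\mu$ and is isotopic to the identity. In the second, $a$ is any $F^k$-invariant class.

\begin{thm}\label{finite}
Suppose that $S$ is closed of positive genus and that $F$ has finitely many periodic points. Then some iterate $F^k$ satisfies one of the following.
\begin{itemize}
\item It is isotopic to the identity, and its mean rotation vector is not in $H_1(S;\Q)$.
\item It is a torus map isotopic to a power of a Dehn twist, and its vertical rotation number is irrational.
\end{itemize}
\end{thm}

The restriction on the isotopy class and the second alternative are in \cite{AZT,LC22}. Rational rotation vectors are excluded by \cite{LC06} on the torus and by \cite{GLP} in higher genus. All of these proofs are topological. In both alternatives $\theta_{F^k}$ takes an irrational value, and by \eqref{flux} so does $\theta_F$.

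\section{Proof of Theorem \ref{main}}\label{mainsection}

Besides Theorem \ref{connect}, we need two statements. Distances refer to a Riemannian metric on $\Sigma$.

\begin{lem}\label{generic}
The following properties hold on a residual subset of $\Diff(\Sigma_P,\omega_0)$.
\begin{enumerate}
\item[(G1)] Every periodic point is a saddle, or is elliptic with irrational rotation number.
\item[(G2)] All intersections of stable and unstable manifolds are transverse.
\item[(G3)] If $B$ is a branch of a saddle with orbit $O$, then for arbitrarily small $\varepsilon>0$ the branch $B$ leaves the closed $\varepsilon$-neighborhood of $O$ and later enters the open one.
\end{enumerate}
\end{lem}

We call a map with these three properties \emph{generic}.

\begin{prop}\label{ends}
Let $\phi$ be generic, and let $W\subset\Sigma_P$ be a connected open set with $\phi^q(W)=W$ for some $q\geq1$. Suppose that $W$ contains no periodic point and meets no unstable branch containing a homoclinic point. Then only finitely many ends of $W$ are periodic under $\phi^q$.
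\end{prop}

\subsection{Setting}
Suppose that no map in $\cV$ has a periodic point in $U$. We may assume that $U$ is connected and, by Lemma \ref{generic}, that $\phi$ is generic. Let $W$ be the component of $\bigcup_{j\in\Z}\phi^j(U)$ containing $U$. Since the total area is finite, there is a least $q\geq1$ with $\phi^q(W)=W$.

Every orbit that meets $W$ also meets $U$, so $W$ contains no periodic point. By (G2) and Theorem \ref{connect}, it meets no unstable branch containing a homoclinic point. Let $F$ be the extension of $\phi^q|_W$ to the end compactification $S$. It preserves the normalized area $\mu$ of $W$. By Proposition \ref{ends}, it has finitely many periodic points.

\subsection{Changing the flux}
Near a smooth simple loop $c\subset W$, choose coordinates $(\vartheta,s)\in\R/\Z\times(-\varepsilon,\varepsilon)$ in which $\mu=d\vartheta\,ds$. Put
\[
h_c^t(\vartheta,s)=(\vartheta+t\rho(s),s),
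\]
where $\rho$ is a bump function of integral one. We claim that there are arbitrarily small compositions $h$ of such maps, supported in a fixed compact set $C\subset W$, for which $F\circ h$ has infinitely many periodic points.

Suppose first that $S$ has positive genus. Choose simple loops $c_i\subset W$ that form a basis of $H_1(S;\Z)$, and let $h$ be the composition of the maps $h_{c_i}^{t_i}$. Then
\[
\theta_{F\circ h}(a)=\theta_F(a)+\sum_i t_i\,a(c_i).
\]
We can choose the $t_i$ arbitrarily small so that the right side is rational on a basis of the invariant classes, hence on all of them. The claim follows from Theorem \ref{finite}.

Suppose next that $S$ is a sphere. By the theorems of Lefschetz and Brouwer, $F$ has two fixed points. By Theorem \ref{annulus}, it has no periodic point in the complementary annulus, and its angular displacement there is bounded in suitable coordinates. Let $\tau$ be the mean displacement, and let $c\subset W$ separate the two fixed points. The displacement of $h_c^t$ has compact support and, for one orientation of $c$, mean $t$. Thus $F\circ h_c^t$ has bounded displacement with mean $\tau+t$. Choose $t$ small with $\tau+t\in\Q$. By the ergodic theorem and Theorem \ref{annulus}(b), the map $F\circ h_c^t$ has a periodic point in the annulus. By (a), it has infinitely many.

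\subsection{Conclusion}
The maps $F\circ h$ and $F$ agree on the ends, so $F\circ h$ has a periodic point in $W$. Put $\phi'=\phi\circ h$. On $W$ we have $(\phi')^q=F\circ h$, so this point is periodic for $\phi'$. Its orbit meets $C$, since otherwise it would be periodic for $\phi$.

Finitely many of the sets $\phi^j(U)$ cover $C$. If $h$ is small, then the corresponding sets $(\phi')^j(U)$ still cover $C$, and $\phi'\in\cV$. The periodic orbit therefore meets $U$, a contradiction.\qed

\section{The connecting lemma}\label{connectsection}

Write $V_r=[-r,r]^2$, and write $|E|$ for the area of a set $E$. Theorem \ref{connect} rests on the following estimate.

\begin{lem}\label{area}
Let $L\subset\R^2$ be a smooth properly embedded line that agrees with the $x$-axis outside a compact set. Let $K\leq0$ be a compactly supported Hamiltonian on $[0,\delta]\times\R^2$. Suppose that each $L_t=\varphi_K^t(L)$ lies in $\{y\geq0\}$, and that $K_t\leq-1/2$ on $L_t\cap V_r$. Then the area $a$ between $L$ and the axis satisfies
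\[
a\geq\frac{2r^2\delta}{\delta+4r^2}.
\]
\end{lem}

\begin{proof}
Straighten $L$ by a compactly supported smooth isotopy, adding a bump far to the right so that $\int y\,dx$ remains equal to $a$. This isotopy of curves is exact, so it is induced by a compactly supported Hamiltonian. It ends at the graph of $u_0'$, for a function $u_0$ equal to $0$ near $-\infty$ and to $a$ near $+\infty$. We can therefore extend $K$ smoothly to $[-1,\delta]$ so that its flow takes this graph at time $-1$ to $L$ at time $0$.

Let $u$ be given by Theorem \ref{selector}. For large $|x|$ we have $\partial_tu=0$, and so $u(t,x)=u_0(x)$. For $t\geq0$, both $\partial_xu$ and $\partial_tu$ are non-negative almost everywhere. In particular, $0\leq u\leq a$ for $t\geq0$.

At almost every point of $[0,\delta]\times[-r,r]$, either $\partial_xu>r$, or $(x,\partial_xu)\in L_t\cap V_r$ and hence $\partial_tu\geq1/2$. Consequently
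\[
2r\delta\leq\int_0^\delta\!\!\int_{-r}^r\Big(\frac{\partial_xu}{r}+2\,\partial_tu\Big)\,dx\,dt\leq\frac{a\delta}{r}+4ra.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{connect}}

\subsubsection{Setting}
A homoclinic point in $U$ can be made transverse by a small local rotation about that point. The Birkhoff--Smale theorem then gives a periodic point in $U$. It therefore suffices to prove the first assertion. Suppose that no map in some neighborhood $\cV$ of $\phi$ has a homoclinic point in $U$.

Let $p$ be the saddle of $B$, and let $\psi=\phi^k$ fix $p$ and its branches. Choose compact local unstable and stable arcs $\alpha_0$ and $\beta_0$ through $p$. The arcs
\[
\alpha_m=\psi^m(\alpha_0),\qquad\beta_n=\psi^{-n}(\beta_0)
\]
increase with $m$ and $n$, and exhaust $W^u(p)$ and $W^s(p)$.

Pick $z\in B\cap U$. Choose a compact arc $J\subset B$ whose interior contains $z$ and, on each side of $z$, a transverse intersection with $W^s(p)$. Take coordinates near $J$ in which $\omega=dx\wedge dy$, the arc $J$ lies on the $x$-axis, and $z=0$.

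By the $\lambda$-lemma, $J$ is a $C^1$-limit of arcs of $B$ disjoint from $J$. After rotating the coordinates by $\pi$ if necessary, infinitely many of these arcs lie above $J$. Together with $J$ and the two stable arcs crossing it, they bound rectangles $R\subset\{y\geq0\}$ of arbitrarily small area. Each has $\partial R\subset W^u(p)\cup W^s(p)$, and has $z$ in the interior of its bottom side.

\subsubsection{A face of small area}
Call the components of $\Sigma_P\setminus(\alpha_m\cup\beta_n)$ the \emph{$(m,n)$-faces}. The point $z$ is not homoclinic. So for large $m$ and any $n$, a single face $E_{m,n}$ contains $(0,y)$ for all small $y>0$. This face decreases with $m$ and $n$. Put $e_m=\lim_{n\to\infty}|E_{m,n}|$. The rectangles above show that $e_m\to0$. We claim that
\begin{equation}\label{zero}
e_m=0\quad\text{for all large }m.
\end{equation}

The map $\psi$ takes the $(m,n)$-faces to the $(m+1,n-1)$-faces. Hence the sum of the squares of their areas depends only on $m+n$; call it $\sigma(m+n)$. Subdividing a face does not increase this sum, so $\sigma$ is non-increasing and converges. Considering the subdivision of $E_{m,n}$ alone gives
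\[
0\leq 2\,|E_{m+1,n}|\,\big(|E_{m,n}|-|E_{m+1,n}|\big)\leq\sigma(m+n)-\sigma(m+n+1).
\]
Letting $n\to\infty$, we find that $e_{m+1}$ is either $0$ or $e_m$. Since $e_m\to0$, this proves \eqref{zero}.

\subsubsection{The perturbation}
Fix one rectangle $R$. Fix $m$ and $n_0\geq0$ with $e_m=0$ and $\partial R\subset\alpha_m\cup\beta_{n_0}$. The set
\[
Y=\bigcup_{j\geq0}\big(\phi^{-j}(\alpha_m)\cup\phi^j(\beta_{n_0})\big)
\]
is a finite union of compact stable and unstable arcs. The forward orbit of $z$ misses the stable arcs and eventually leaves the unstable ones. Thus $\phi^l(z)\notin Y$ for some $l\geq1$. Choose $r>0$ so small that:
\begin{itemize}
\item $V_{2r}\subset U$, the upper half of $V_{2r}$ lies in $R$, and $V_{2r}\cap\alpha_m$ lies on the axis;
\item the sets $V_{2r},\phi(V_{2r}),\dots,\phi^l(V_{2r})$ are pairwise disjoint, and the last one misses $Y$.
\end{itemize}
Let $H\geq0$ be a smooth function supported in $\phi^l(V_{2r})$ and equal to $1$ on $\phi^l(V_r)$. Choose $\delta>0$ such that
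\[
\phi_t=\phi\circ\varphi_H^t\in\cV\qquad\text{for }0\leq t\leq\delta.
\]
We have $\phi_t=\phi$ near $Y$, so $\alpha_m$ and $\beta_{n_0}$ are still unstable and stable arcs of $p$ for $\phi_t$. We also have $\phi_t^l=\phi^l$ on $V_{2r}$, so every $\phi_t$-orbit that meets $\supp H$ meets $U$.

The numbers $m$, $r$ and $\delta$ are now fixed. We will bound $|E_{m,n}|$ from below independently of $n$.

\subsubsection{Moving the stable arc}
Let $n\geq n_0$ be such that $N=kn>l$. The isotopy $\Phi_t=\phi_t^{-N}\circ\phi^N$ takes $\beta_n$ to $\phi_t^{-N}(\beta_0)$, which is a stable arc of $\phi_t$. By the chain rule, $\Phi_t$ is the Hamiltonian flow of $-G_t$, where
\[
G_t=\sum_{j=0}^{N-1}H\circ\phi_t^j\geq0.
\]
The function $G_t$ vanishes near $\beta_{n_0}$, and the term $j=l$ shows that $G_t\geq1$ on $V_r$.

The compact set
\[
Z=\bigcup_{0\leq t\leq\delta}\ \bigcup_{j=0}^{N-1}\big(\Phi_t(\beta_n)\cap\phi_t^{-j}(\supp H)\big)
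\]
is disjoint from $\alpha_m$. Indeed, a common point would be homoclinic for some $\phi_t$, and its orbit would meet $U$. Choose a smooth function $0\leq\chi\leq1$ equal to $1$ near $Z$ and to $0$ near $\alpha_m$, and put $K_t=-\chi G_t$.

Near $\Phi_t(\beta_n)$ we have $K_t=-G_t$, so $\varphi_K^t=\Phi_t$ on $\beta_n$. It follows that
\begin{equation}\label{negative}
K_t\leq-1\quad\text{on }\varphi_K^t(\beta_n)\cap V_r.
\end{equation}
Moreover, $K$ vanishes near $\alpha_m\cup\beta_{n_0}$, and this set contains $\partial R$. We restrict $K$ to $R$ and extend it by zero to $\R^2$.

\subsubsection{Applying the area estimate}
Call $w\in\R^2$ \emph{bad} if, for some $t\in[0,\delta]$, the point $\varphi_K^t(w)$ lies in $V_r$ and satisfies $K_t(\varphi_K^t(w))\geq-1/2$. The bad points form a compact set. By \eqref{negative}, no point of $\beta_n\cap R$ is bad. The points of $\alpha_m\cap R$ and of the axis do not move, so among them only those of $I=[-r,r]\times\{0\}$ are bad. Thus all bad points on the boundary of $E=E_{m,n}$ lie in $I$.

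The face $E$ is an open disk, because it lies in $R$ and $\alpha_m\cup\beta_n$ is connected. The segment $I'=(-2r,2r)\times\{0\}$ lies in $U$, so it misses $\beta_n$. Hence $E$ borders all of $I'$, from above only, and $E\cup I'$ is homeomorphic to a closed half-plane. Its bad points form a compact subset. We can therefore find a smooth arc in $E\cup I'$, with endpoints on $I'$ on either side of $I$, which has no bad point and cuts off a half-disk of $E\cup I'$.

Extend this arc to the left and right along the axis and smooth the two corners. The result is a line $L\subset\{y\geq0\}$ with no bad point, which encloses area at most $|E|$ with the axis. The flow of $K$ preserves $\{y\geq0\}$, so Lemma \ref{area} gives
\[
|E_{m,n}|\geq\frac{2r^2\delta}{\delta+4r^2}
\]
for all large $n$. This contradicts $e_m=0$.\qed

\section{Generic maps}\label{genericsection}

We prove Lemma \ref{generic} and the following consequence of it.

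\begin{lem}\label{few}
A generic map has at most $5g$ saddles without homoclinic points.
\end{lem}

\subsection{Proof of Lemma \ref{generic}}
The genericity of (G1) and (G2) is Robinson's conservative Kupka--Smale theorem \cite{Robinson}. Its perturbations are local, so it applies to $\Sigma_P$ after exhausting by compact sets.

For (G3), fix $n\geq1$ and a compact subset of $\Sigma_P$. For an open dense set of maps, the orbits of period at most $n$ that meet this subset are finitely many, and each is hyperbolic or elliptic. For each of their branches, the condition that (G3) hold with some $\varepsilon<1/n$ is open. By the Baire property it suffices to show that this condition is dense. We treat an unstable branch $B$ of a saddle $p$, invariant under $\phi^k$; for stable branches, use the inverse map.

Choose $\varepsilon<1/n$ so that $B$ leaves the closed $\varepsilon$-neighborhood of the orbit $O$ of $p$. Choose $z\in B$ near $p$, and a small disk $D$ about $z$, such that $D,\phi^{-1}(D),\dots,\phi^{-k}(D)$ lie in the open $\varepsilon$-neighborhood of $O$. By shrinking $D$, we arrange that it misses $O$ and all points $\phi^{-j}(z)$ with $j\geq1$, and that all return times to $D$ are as large as we wish.

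By Poincar\'e recurrence, there are points $z'$ arbitrarily close to $z$ that return to $D$. Take a small Hamiltonian diffeomorphism $h$ supported in $D$ with $h(z)=z'$. For $\phi\circ h$, the point $z$ lies on the continuation of $B$, and its orbit returns to $D$ after a long time. One of the $k$ points preceding this return lies on the same branch. It is within $\varepsilon$ of $O$, and it comes after the branch has left the closed $\varepsilon$-neighborhood.\qed

\subsection{Proof of Lemma \ref{few}}
Take a finite invariant set of $s$ saddles without homoclinic points. Let $\psi$ be an iterate that fixes these saddles and their branches. We show that $s\leq5g$.

\subsubsection{Quadrants}
Near each of the saddles there are continuous coordinates in which $\psi(x,y)=(2x,y/2)$. By reflecting and rescaling them, we can place an arbitrarily small copy of
\[
Q=\{0\leq x,y\leq2,\ xy\leq1/2\}
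\]
in any of the four quadrants. Its \emph{entrance} $Q\cap\{y\geq1\}$ and its \emph{exit} $Q\cap\{x\geq1\}$ are disjoint and path-connected. A point of $Q$ outside the entrance has its preimage in $Q$. So an unstable branch coming from outside first meets $Q$ in the entrance. Likewise, a stable branch coming from outside first meets $Q$ in the exit.

Let $C_1,\dots,C_m$ be the distinct sets that are minimal under inclusion among the closures in $\Sigma$ of the $4s$ branches. By (G3) and the absence of homoclinic points, $C_a$ accumulates at one of our saddles $q_a$ from within an open quadrant. Let $Q_a$ be a small copy of $Q$ in this quadrant, and let $B_a^u$ and $B_a^s$ be the two branches bounding the quadrant.

Since $C_a$ is closed and invariant, it meets both of these branches. It contains them by Theorem \ref{mather}(a), and it is the closure of each by minimality. In particular, $B_a^u$ and $B_a^s$ both meet the interior of $Q_a$. Also, each of the $4s$ branches meets the interior of some $Q_a$, because its closure contains some $C_a$.

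If $b\neq a$, then $C_b$ misses $B_a^u\cup B_a^s$, since otherwise it would contain $C_a$. So $C_b$ does not accumulate at $q_a$ within this quadrant. If $q_b=q_a$, the two quadrants share no branch and are therefore opposite. After shrinking the sets $Q_a$, we have
\[
Q_a\cap(C_b\cup Q_b)\subset\{q_a\}\qquad\text{for }b\neq a.
\]

\subsubsection{Bounding $m$}
Follow $B_a^u$ from $q_a$ out of $Q_a$, up to its first return to $Q_a$. Close this arc by a straight segment to $q_a$. Do the same with $B_a^s$. The two return points lie off the axes, in the entrance and the exit respectively. Since there is no homoclinic point, the two loops meet only at $q_a$, and they cross there.

Loops with different indices are disjoint, except that they may touch at a common saddle from opposite quadrants. The mod $2$ intersection form of $\Sigma$ thus has rank at least $2m$. Hence $m\leq g$.

\subsubsection{Bounding $s$}
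At least $s-m$ of our saddles are not among the $q_a$; call them $p_i$. Follow both unstable branches of $p_i$ until they first meet $\bigcup_aQ_a$. Continue each within the entrance that it reaches, up to a base point chosen once for that entrance. This gives a path $\Gamma_i^u$ through $p_i$. Define $\Gamma_i^s$ in the same way, using stable branches and exits.

The paths $\Gamma_i^u$ and $\Gamma_j^s$ meet only at transverse intersections of $W^u(p_i)$ with $W^s(p_j)$. For $i=j$ they meet only at $p_i$. There is no heteroclinic cycle among the $p_i$, since a cycle would give a homoclinic point. After reordering, the mod $2$ intersection matrix $(\Gamma_i^u\cdot\Gamma_j^s)$ is therefore triangular, with ones on the diagonal.

Among the mod $2$ combinations of the $\Gamma_i^u$, the cycles form a subspace of codimension at most $m$. The same holds for the $\Gamma_j^s$. The intersection pairing between these two spaces of cycles has rank at least $(s-m)-2m$. Hence $s-3m\leq2g$, and so $s\leq5g$.\qed

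\section{Proof of Proposition \ref{ends}}\label{endsection}

Put $\psi=\phi^q$, and let $S$ be the end compactification of $W$.

\subsection{Holes}
Call an end $b$ \emph{ordinary} if there is a closed disk $D\subset\Sigma_P$, with $\partial D\subset W$, such that $D\cap W$ is the trace on $W$ of a neighborhood of $b$ in $S$. Loops in $W$ shrinking to $b$ then bound nested disks in $D$. Their intersection $X_b$ is a component of $\Sigma\setminus W$, which we call the \emph{hole} of $b$. The set $D\setminus W$ is the union of the holes of the ends in this neighborhood. The map $\psi$ permutes the ordinary ends and their holes.

At most $2g+\#P$ ends are not ordinary. To see this, separate finitely many such ends from one another by a compact connected subsurface $W'\subset W$. Each of them lies beyond its own boundary circle of $W'$, and this circle does not bound a disk component of $\Sigma_P\setminus W'$. A complementary component with $j\geq2$ boundary circles contributes at least $j-1\geq j/2$ to the genus of $\Sigma$. A component with one boundary circle, if it is not a disk, contains a handle or a puncture. The bound follows.

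At most $5g$ holes consist of a single saddle. Indeed, if $\{p\}$ is a component of $\Sigma\setminus W$, then every branch of $p$ meets $W$. By hypothesis $p$ has no homoclinic point, and Lemma \ref{few} applies.

\subsection{The index of a periodic hole}\label{index}
Let $X$ be a hole, other than a single saddle, with $\psi^j(X)=X$ for some $j\geq1$. Compactify $\Sigma\setminus X$ by a circle: the circle of tangent directions if $X$ is a point, and the circle of prime ends otherwise. The rotation number of $\psi^j$ on this circle is irrational. For a point, this is (G1). Otherwise, a rational rotation number would give a prime end fixed by an iterate. Theorem \ref{mather}(b) would then give a saddle connection, contrary to (G2).

It follows that the fixed points of $\psi^j$ in $X$ have total index $1$. Indeed, replace $X$ by a disk bounded by the added circle, and extend the map radially. Collapsing $X$, or collapsing this disk, gives the same quotient map and does not change cohomology. So the old and new maps have the same Lefschetz number. They agree outside $X$, and hence $X$ has the same index as the disk. The disk is invariant and has no fixed point on its boundary, so its index is $1$.

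\subsection{Applying the Poincar\'e--Birkhoff theorem}
Suppose that infinitely many ends are periodic. Choose a finite invariant set $\cE$ of at least three ends, containing all ends that are not ordinary and all ends whose hole is a single saddle. Then
\[
M=W\cup\bigcup_{b\notin\cE}X_b
\]
is a connected $\psi$-invariant open subset of $\Sigma_P$ with exactly $\#\cE$ ends. It therefore admits a complete hyperbolic metric of finite area. Each hole in $M$ has a disk neighborhood in $M$, so it lifts homeomorphically to the universal cover $\D$.

Pick a periodic end $b\notin\cE$, and replace $\psi$ by an iterate that fixes $b$. Let $\widetilde\psi$ be a lift of $\psi|_M$ that preserves a lift $\widetilde X$ of $X_b$. Compactify $\D\setminus\widetilde X$ to a closed annulus $A$, using $\partial\D$ and the circle of Section \ref{index}. The map $\widetilde\psi$ extends to $A$. Its rotation number is irrational on the inner circle, and rational on $\partial\D$ by Theorem \ref{nielsen}.

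An essential simple loop in the interior of $A$ meets its image, because the two loops bound disks in $\D$ that contain $\widetilde X$ and have the same area for the lift of $\omega$. Choose a reduced fraction $c/d$ strictly between the two boundary rotation numbers. By Theorem \ref{PB}, the set $\cC$ of fixed points of $\widetilde\psi^d$ with rotation number $c/d$ under $\widetilde\psi$ is non-empty. It is compact and misses $\partial A$, so it is finite by (G1). It is a Nielsen class of $\widetilde\psi^d$ on $A$, and this map is homotopic to a rotation without fixed points. Hence the total index of $\cC$ is zero.

On the other hand, $W$ contains no periodic point. So each point of $\cC$ lies in a lifted hole $\widetilde X'\subset A$, which is invariant under $\widetilde\psi^d$ and is not a single saddle. The continuum $\widetilde X'$ lifts homeomorphically to the universal cover of $A$. Thus all fixed points of $\widetilde\psi^d$ in $\widetilde X'$ have the same rotation number, and so they all belong to $\cC$. By Section \ref{index}, their indices add up to $1$. The total index of $\cC$ is therefore the number of lifted holes that it meets, which is positive. This contradiction proves Proposition \ref{ends}, and completes the proof of Theorem \ref{main}.\qed

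\end{document}
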